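\documentclass[11pt,letterpaper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{introA}{Theorem~\ref{thm-main}}
\newtheorem*{introB}{Theorem~\ref{thm-NP}}
\newtheorem*{introC}{Corollary~\ref{cor-sc}}
\newtheorem*{introD}{Corollary~\ref{cor-further}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\NP}{\textsc{NP}}
\newcommand{\PSPACE}{\textsc{PSPACE}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\defect}{\mathsf{def}}
\newcommand{\Ball}{\mathsf{B}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\from}{\colon}

\begin{document}

\title[Compressed isomorphisms of hyperbolic groups]{The isomorphism problem for torsion-free hyperbolic groups lies in NP}
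\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that any two isomorphic torsion-free hyperbolic groups admit an isomorphism which, together with its inverse, is given by straight-line programs of polynomial size. The bound is an absolute polynomial in the lengths of the two presentations and their isoperimetric constants. We deduce that the isomorphism problem for Dehn presentations of torsion-free groups lies in $\NP$. The problem is at least as hard as graph isomorphism. The proof also places the compressed word problem for these groups in $\NP$ when the group is part of the input.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

All three of Dehn's decision problems~\cite{Dehn} are solvable for the hyperbolic groups of Gromov~\cite{Gromov}. The first two have very efficient solutions. In a fixed hyperbolic group the word and conjugacy problems take linear time~\cite{EpsteinHolt}. Holt, Lohrey, and Schleimer~\cite{HLS} showed that both stay in polynomial time when the input words are compressed by straight-line programs. A product of automorphisms is naturally such a program, so their theorem also solves the word problem of the automorphism group in polynomial time.

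Much less is known about the third problem. The \emph{isomorphism problem} was solved by Sela~\cite{Sela95} for rigid torsion-free hyperbolic groups, by Dahmani and Groves~\cite{DahmaniGroves} for all torsion-free ones, and by Dahmani and Guirardel~\cite{DG} in general. These algorithms run unbounded searches in parallel. That one of the searches stops is proved by passing to a limiting action on a real tree, and this gives no estimate for the running time; see the discussion in~\cite{GKL}. The underlying question is how complicated the simplest isomorphism between two hyperbolic groups can be. We answer it, for torsion-free groups, in terms of compression.

\subsection{This paper}

A \emph{hyperbolic presentation} is a finite presentation together with an integer $K \geq 1$ so that every word $u$ representing the identity has area at most $K|u|$. Its \emph{size} is the sum of $K$, the number of generators, and the lengths of the relators. For a Dehn presentation we may take $K = 1$. The \emph{cost} of a homomorphism is the size of a smallest straight-line program that produces the images of the generators. Our main result is the following.

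\begin{introA}
There is a polynomial $p$ with the following property. Suppose that $G$ and $G'$ are isomorphic torsion-free groups, given by hyperbolic presentations of size at most $N$. Then there is an isomorphism $\phi \from G \to G'$ so that both $\phi$ and $\phi^{-1}$ have cost at most $p(N)$.
\end{introA}

Checking such a pair of programs means solving instances of the compressed word problem. The algorithm of~\cite{HLS} is designed for a fixed group: it searches through a ball whose cardinality may be exponential in $N$. In Theorem~\ref{thm-cwp} we give certificates for the compressed word problem whose size is polynomial in $N$ as well. This has the following consequence.

\begin{introB}
The isomorphism problem for hyperbolic presentations of torsion-free groups lies in $\NP$.
\end{introB}

In particular the problem can be solved in polynomial space, and in single exponential time. The hypotheses on the input are a promise, which is used only to show that a short certificate exists. An accepted certificate proves that the groups are isomorphic, whatever the presentations are. We do not treat groups with torsion.

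Here is an outline of the proof. In Section~\ref{sec-hyp} we construct canonical representatives, in the sense of Rips and Sela, whose errors have polynomial diameter. These lift an unknown isomorphism to an epimorphism of free groups that takes relators to relators. In Section~\ref{sec-graphs} we factor the epimorphism through a sequence of small graphs. We have no bound on the length of the sequence, but the rank can drop only a few times. A stretch of constant rank is governed by a square complex which, away from its vertices and a few edges, is a surface. A homeomorphism of this surface shortens the whole stretch at once. In Section~\ref{sec-iso} we return to the groups. There the shortened map is still onto, and so the Hopf property makes it an isomorphism.

\subsection{Applications}

For small cancellation presentations the hypotheses can be checked in polynomial time, so no promise is needed. This class also shows that a deterministic polynomial-time algorithm would give one for graph isomorphism.

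\begin{introC}
The isomorphism problem for finite $C'(1/6)$ presentations in which no relator is a proper power lies in $\NP$. Graph isomorphism reduces to it in polynomial time.
\end{introC}

The step of the proof that bounds $\phi^{-1}$ applies to any system of equations. So we also obtain the following.

\begin{introD}
The following problems lie in $\NP$, where the groups are torsion-free and are given in the input by hyperbolic presentations.
\begin{enumerate}
\item Decide if a given straight-line program defines an isomorphism from $G$ to $G'$.
\item Decide if a given finite system of equations has a solution in $G$.
\end{enumerate}
\end{introD}

\subsection{Related work}

\subsubsection{Complexity of isomorphism}
Published bounds concern special families of hyperbolic groups. S\'enizergues and Wei{\ss}~\cite{SW} place the problem in $\PSPACE$ for virtually free presentations. Dietrich, Elder, Piggott, Qiao, and Wei{\ss}~\cite{DEPQW} place it in $\Sigma_3^{\mathrm{P}}$ for plain groups given by suitable rewriting systems. For generic presentations see Kapovich~\cite{Kapovich} and the references there. Touikan~\cite{Touikan} computes Grushko decompositions using tracks and a version of Makanin's process.

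\subsubsection{Equations}
Ciobanu and Elder~\cite{CE} solve equations over a fixed hyperbolic group in polynomial space. Quadratic equations are treated in~\cite{KMTV}. Plandowski and Rytter~\cite{PR} found that shortest solutions of word equations compress to a size polylogarithmic in their length; see~\cite{DKM} for hyperbolic groups. Lemma~\ref{lem-literal} is a statement of this kind. The bound in Theorem~\ref{thm-graphs}, by contrast, does not involve the length. We make no claim about equations in free monoids, or about rational constraints.

\subsubsection{Sources of the methods}
Cylinders and their slices are due to Rips and Sela~\cite{RS}. We keep their slices but define the cylinders differently. Lazarovich~\cite{Lazarovich} uses exponential convergence for a related purpose, and globally stable cylinders are studied in~\cite{PSZ}. The way we use free indecomposability goes back to Delzant~\cite{Delzant}. The rounds of Section~\ref{sec-rounds} are an adaptation of Je\.z's recompression~\cite{Jez,DJP}. The square complex is Guirardel's core~\cite{Guirardel}. Its hyperplanes are studied in~\cite{BBC}, and Whitehead graphs are used to study cuts of the boundary in~\cite{CM}. The surface homeomorphism is supplied by a theorem of Matou\v{s}ek, Sedgwick, Tancer, and Wagner~\cite{MSTW}. Real trees and JSJ decompositions enter only through Sela's proof of the Hopf property~\cite{Sela99}.

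\section{General notation}

We write $\poly(a, b, \ldots)$ for a quantity bounded by a polynomial in the arguments. The polynomial is always absolute; it does not depend on any group.

\subsection{Programs}

Suppose that $E$ is a finite alphabet. A \emph{straight-line program} over $E$ is a list of variables. Each has a right-hand side, which is a word in the letters, the earlier variables, and their inverses. By repeated substitution, without cancellation, each variable \emph{evaluates} to a word over $E^{\pm 1}$. The \emph{size} of the program is the number of variables plus the total length of the right-hand sides. We use the following facts, which hold uniformly in $E$; see~\cite{Lohrey} or~\cite[Section~4]{HLS}.

\begin{itemize}
\item The word $a^m$ has a program of size $O(\log(|m| + 2))$.
\item A program for a prescribed factor of an evaluation can be found in polynomial time.
\item A program for a non-empty word $u$ can be put in \emph{normal form} in polynomial time. In this form every right-hand side is an element of $E^{\pm 1}$ or a product of two variables, and every variable evaluates to a factor of $u$.
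\item Equality of two evaluations can be tested in polynomial time~\cite{Plandowski}.
\end{itemize}

A homomorphism between groups with given finite generating sets has \emph{cost at most $c$} if one program of size at most $c$ produces words for the images of all of the generators. The cost of a composition is at most the sum of the costs.

The \emph{length} of a presentation is the number of generators plus the total length of the relators. A presentation is \emph{triangular} if every relator is a word, possibly unreduced, of length three. Adding generators makes any presentation triangular. This changes the length by at most a constant factor, and the isomorphisms in both directions have linear cost.

\subsection{Marked graphs}

Graphs may have loops and multiple edges. We write $\bar{e}$ for the reverse of an oriented edge $e$.

\begin{definition}
A \emph{marked graph} $(R, w)$ is a finite connected graph $R$ with a list $w = (w_1, \ldots, w_m)$ of closed edge paths, called its \emph{loops}. Its \emph{size} is the number of vertices and edges plus the total length of the loops.

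A \emph{morphism} $f \from (R, w) \to (R', w')$ is a map, sending vertices to vertices and edges to edge paths, so that
\begin{itemize}
\item $f$ is surjective on fundamental groups, and
\item $f(w_i)$ is freely homotopic to $w'_i$ for all $i$.
\end{itemize}
Its \emph{cost} is the least size of a program, over the edges of $R'$, that produces all of the paths $f(e)$.
\end{definition}

Morphisms compose, and again costs are subadditive. A \emph{fold} identifies two edges having the same initial vertex. Folds are surjective on fundamental groups.

\section{Hyperbolic groups}
\label{sec-hyp}

Throughout this section $G$ is a torsion-free group with a hyperbolic presentation of size at most $N$. Let $d$ be the word metric, let $|g| = d(1, g)$, and let $\Ball(x, r) \subseteq G$ be the closed ball. It has at most $(2N + 1)^r$ elements. The Gromov product is
\[
(x \cdot y)_p = \tfrac{1}{2} \bigl( d(p, x) + d(p, y) - d(x, y) \bigr).
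\]
The hyperbolicity constant of the Cayley graph is bounded by a polynomial in the isoperimetric constant and the length of a longest relator; see~\cite[Proposition~15]{Ollivier} or the proof of~\cite[Theorem~III.H.2.9]{BH}. So there is a positive integer $\delta = \poly(N)$ such that
\[
(x \cdot z)_p \geq \min\{ (x \cdot y)_p, (y \cdot z)_p \} - \delta
\quad \mbox{and} \quad
d(p, [x, y]) \leq (x \cdot y)_p + \delta
\]
for all $p, x, y, z \in G$ and all geodesics $[x, y]$. We also need the following theorem of Sela~\cite{Sela99}.

\begin{theorem}
\label{thm-hopf}
Every surjective endomorphism of a torsion-free hyperbolic group is an automorphism. \qed
\end{theorem}

A \emph{triangle} is a triple of elements of $G$, not necessarily distinct. For the next two lemmas we fix a list of at most $n$ triangles.

\begin{lemma}
\label{lem-cylinders}
There is a number $t_0 = \poly(N, n)$ and there are sets $C(x, y) \subseteq G$, for $x, y \in G$, with the following properties.
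\begin{enumerate}
\item We have $C(y, x) = C(x, y)$ and $C(gx, gy) = gC(x, y)$.
\item For any geodesic $[x, y]$, the set $C(x, y)$ contains its vertices and lies in the $6\delta$--neighbourhood of those vertices.
\item If $x, y, z$ are the vertices of a listed triangle, in any order, then $C(x, y)$ and $C(x, z)$ agree inside $\Ball(x, (y \cdot z)_x - t_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $\rho_p(x, y) = 2^{-(x \cdot y)_p / 2\delta}$. Let $d_p(x, y)$ be the infimum of $\sum \rho_p(x_{i-1}, x_i)$ over all chains $x = x_0, \ldots, x_m = y$ with $m \geq 1$. This function is symmetric and satisfies the triangle inequality. Also, $d_{gp}(gx, gy) = d_p(x, y)$. As in the usual construction of visual metrics, we have
\[
\rho_p / 2 \leq d_p \leq \rho_p.
\]
To see the first inequality, note that $\rho_p(x_0, x_m) \leq 2 \max_i \rho_p(x_{i-1}, x_i)$ when $m \leq 3$. Any chain of sum $s$ consists of one link and at most two shorter chains, each of sum at most $s/2$. By induction on $m$ we get $\rho_p(x_0, x_m) \leq 2s$.

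For a threshold $\theta \in [1/4, 1/2]$, to be chosen, define
\[
C(x, y) = \{ p \in G : d_p(x, y) \geq \theta \}.
\]
Property (1) is clear. Vertices $p$ of $[x, y]$ have $\rho_p(x, y) = 1$, and so lie in $C(x, y)$. Conversely, any $p \in C(x, y)$ has $(x \cdot y)_p \leq 4\delta$. This gives (2).

Suppose that $p$ violates (3) at the vertex $x$ of a listed triangle. Then $\theta$ lies between $d_p(x, y)$ and $d_p(x, z)$. Since $(y \cdot z)_p \geq (y \cdot z)_x - d(x, p)$, these two numbers differ by at most
\[
d_p(y, z) \leq 2^{-((y \cdot z)_x - d(x, p)) / 2\delta}.
\]
Also, $p$ is within $6\delta$ of a vertex of $[x, y] \cup [x, z]$. For each value of $d(x, p)$ there are at most $V = 2(12\delta + 1)(2N + 1)^{6\delta}$ such elements. Summing a geometric series, we find that the thresholds for which (3) fails have measure at most $3n \cdot V \cdot 4\delta \cdot 2^{-t_0 / 2\delta}$. This is less than $1/4$ for some $t_0 = O(\delta \log(n \delta V))$. So a suitable $\theta$ exists.
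\end{proof}

\begin{lemma}
\label{lem-sequences}
There is a number $t = \poly(N, n)$ and, for all $x, y \in G$, there is a sequence $\sigma(x, y)$ of distinct elements of $C(x, y)$, with the following properties. The sequence $\sigma(x, x)$ is empty, $\sigma(y, x)$ is the reverse of $\sigma(x, y)$, and $\sigma(gx, gy) = g\sigma(x, y)$. Furthermore, the vertices of each listed triangle carry integers $j_x, j_y, j_z \geq 0$ so that the following hold for every ordering of the vertices.
\begin{enumerate}
\item The first $j_x$ terms of $\sigma(x, y)$ and $\sigma(x, z)$ agree.
\item Write $\sigma(x, y) = (p_1, \ldots, p_m)$ and set $p_0 = x$ and $p_{m+1} = y$. Then $j_x + j_y \leq m$, and $\{ p_i : j_x \leq i \leq m + 1 - j_y \}$ has diameter at most $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $x \neq y$. Write $h(p) = d(x, p)$. For $p, q \in C(x, y)$, Lemma~\ref{lem-cylinders}(2) gives
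\begin{equation}
\label{eq-thin}
d(p, q) \leq |h(p) - h(q)| + 24\delta, \qquad 0 \leq h(p) + d(p, y) - d(x, y) \leq 12\delta.
\end{equation}
Write $q \prec p$ if $d(p, q) > 100\delta$ and $h(q) < h(p)$. By \eqref{eq-thin}, swapping $x$ and $y$ reverses this relation. Define
\[
D_{xy}(p) = \#\{ q \in C(x, y) : q \prec p \} - \#\{ q \in C(x, y) : p \prec q \}.
\]
Thus $D_{yx} = -D_{xy}$. If $h(p') \geq h(p) + 200\delta$, then $q \prec p$ implies $q \prec p'$, and $p' \prec q$ implies $p \prec q$. Also $p \prec p'$. Hence
\begin{equation}
\label{eq-monotone}
h(p') \geq h(p) + 200\delta \quad \mbox{implies} \quad D_{xy}(p') > D_{xy}(p).
\end{equation}
The non-empty level sets of $D_{xy}$, in increasing order, are the \emph{slices}. As $G$ is torsion-free, it acts freely on its finite non-empty subsets. So we may choose, equivariantly, one element of each such subset. Let $\sigma(x, y)$ list the chosen elements of the slices.

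By \eqref{eq-monotone}, the values of $h$ at consecutive terms differ by at most $400\delta$: after a larger increase, some vertex of $[x, y]$ would lie in an intermediate slice. Similarly $h(p_1) < 200\delta$, and likewise at $y$. Thus $d(p_i, p_{i+1}) \leq 500\delta$ for $0 \leq i \leq m$.

Now take a listed triangle and set $r = (y \cdot z)_x - t_0$. If $p$ is an element of the cylinders with $h(p) \leq r - 200\delta$, then $p \prec q$ for every $q$, in either cylinder, outside of $\Ball(x, r)$. So $D_{xy} - D_{xz}$ is constant on such $p$. Suppose that $h(p) \leq r - 400\delta$. By \eqref{eq-monotone} the slices up to and including that of $p$, in either cylinder, lie in $\Ball(x, r - 200\delta)$. So they are the same slices in the same order. Let $j_x$ be the largest index $j \in [1, m]$ with $h(p_j) \leq r - 400\delta$, or zero if there is none. Both sides at $x$ give the same number, and (1) holds.

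The first $j_x$ terms are at distance less than $(y \cdot z)_x$ from $x$. The last $j_y$ terms are at distance less than $(x \cdot z)_y$ from $y$. These two products add up to $d(x, y)$, so $j_x + j_y \leq m$. By \eqref{eq-thin}, on the remaining terms $h$ is within $t_0 + 412\delta$ of $(y \cdot z)_x$. So (2) holds with $t = 2t_0 + 2000\delta$.
\end{proof}

The set in (2) has polynomial diameter, but it may have exponentially many elements. This is why we keep track of a logarithm in Theorem~\ref{thm-graphs}.

\section{Compressed morphisms of graphs}
\label{sec-graphs}

\subsection{Homotopy equivalences}

We use the following theorem of Matou\v{s}ek, Sedgwick, Tancer, and Wagner~\cite{MSTW}. All curves and maps are piecewise linear and in general position.

\begin{theorem}
\label{thm-untangle}
Let $Q$ be a compact surface with boundary, orientable or not. Suppose that $A$ and $B$ are two systems, each consisting of at most $m$ disjoint properly embedded arcs. Then there is a homeomorphism $h$ of $Q$, fixing $\partial Q$ pointwise, so that $h(A)$ and $B$ cross $O(m^4)$ times. The constant does not depend on the genus or the number of boundary components. \qed
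\end{theorem}

\begin{proposition}
\label{prop-equivalence}
Suppose that $(R, w)$ and $(R', w')$ have size at most $n$ and have the same rank. If there is a morphism from the first to the second, then there is one of cost $\poly(n)$.
\end{proposition}

\begin{proof}
Free groups of finite rank are Hopfian, so the given morphism is a homotopy equivalence.

\smallskip
\emph{Step 1: Reduction.}
Collapsing maximal trees, we may assume that $R$ and $R'$ are roses. We cyclically reduce the loops and discard the trivial ones. The \emph{Whitehead graph} of $w$ has a vertex for each oriented petal and an edge from $\bar{a}$ to $b$ for each cyclic occurrence of $ab$ in a loop. We use two classical facts; see~\cite{Stallings}. First, if a component with at least one edge has a cut vertex, or is not closed under inversion, then a Whitehead automorphism shortens $w$. Second, if the graph is connected and has no cut vertex, then the free group has no non-trivial free splitting in which all of the loops are elliptic.

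A Whitehead automorphism and its inverse have cost $O(n)$. After applying at most $n$ of them on each side, the first fact no longer applies. The components then give a decomposition $\pi_1(R) = F_0 * F_1 * \cdots * F_k$. Here $F_0$ is generated by the unused petals, and every loop lies in some $F_i$ with $i \geq 1$. There is a similar decomposition of $\pi_1(R')$. By the second fact, for $i \geq 1$, the given isomorphism takes $F_i$ into a conjugate of the factor $F'_i$ that contains the corresponding loops. The same holds for its inverse. Free factors are malnormal, so we obtain isomorphisms $F_i \to F'_i$ that respect the conjugacy classes of the loops. It follows that $F_0$ and $F'_0$ have equal rank.

So it suffices to treat one pair $F_i, F'_i$. Rank one is trivial. Thus we may assume that the rank is at least two, and that both Whitehead graphs are connected and without cut vertices. We use the given isomorphism to identify both fundamental groups with one group $F$. Let $T$ and $T'$ be the universal covers of $R$ and $R'$. Both have boundary $\partial F$.

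\smallskip
\emph{Step 2: The core.}
Each edge of $T$ or $T'$ divides $\partial F$ into two closed and open \emph{halves}. We call this partition a \emph{wall}. Two walls \emph{cross} if all four intersections of their halves are non-empty. Walls from the same tree do not cross, and only finitely many halves are nested between two given ones. So the halves, ordered by inclusion, are the half-spaces of a CAT(0) cube complex $\widetilde{X}$ of dimension at most two; see~\cite[Lecture~2]{Sageev}. Its hyperplanes correspond to the walls. Forgetting all walls but those of one tree gives equivariant maps from $\widetilde{X}$ to $T$ and to $T'$, with connected fibres. In particular $F$ acts freely. Set $X = F \backslash \widetilde{X}$. We obtain homotopy equivalences $q \from X \to R$ and $q' \from X \to R'$.

Let $W$ be a wall of $T'$. An edge of $T$ crosses $W$ exactly when it lies in the convex hulls of both halves of $W$. These edges, if there are any, form a finite subtree $\tau(W)$ of $T$. The hyperplane of $W$ is the tree dual to the walls crossing $W$. So it is a copy of $\tau(W)$, or a point. The same holds with the trees swapped. Thus $X$ is compact. Let $H$ and $H'$ be the preimages, under $q$ and $q'$, of the midpoints of the petals. Each is a disjoint union of at most $n$ two-sided finite trees, and $X - H$ is connected.

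Every non-trivial element of $F$ translates a combinatorial geodesic line in $\widetilde{X}$, by~\cite{Haglund}. Such a line crosses each wall at most once, so it projects without backtracking to the axes in $T$ and $T'$. Hence the loops are represented in $X$ by closed edge paths of total length at most $2n$. We fix such paths.

\smallskip
\emph{Step 3: The hyperplanes have few leaves.}
Let $W$ be a wall of $T'$ with halves $A$ and $B$. Let $v$ be a leaf of $\tau(W)$ and let $e_0$ be the edge of $\tau(W)$ at $v$. The \emph{shadow} of an edge at $v$ is the set of ends of $T$ reached from $v$ through that edge. The shadow of $e_0$ meets both $A$ and $B$. No other edge at $v$ crosses $W$, so each of the other shadows lies in $A$ or lies in $B$. Both possibilities occur, as $e_0$ crosses $W$.

The Whitehead graph remains connected when the vertex corresponding to $e_0$ is removed. So some conjugate of some $w_i$ has an axis that passes through $v$, avoids $e_0$, and has one end in $A$ and the other in $B$. This axis meets $\tau(W)$ only in $v$. Therefore distinct leaves give distinct axes. In $T'$ all of the corresponding axes run through the edge of $W$. So their number is at most the number of times $w'$ traverses the corresponding petal. Summing over the petals, we find that $H'$ has at most $n$ leaves. By symmetry the same holds for $H$.

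\smallskip
\emph{Step 4: Untangling.}
Call an edge of $X$ \emph{special} if it lies on one of the fixed paths, or if the number of sides of squares attached to it is not two. The latter number is the valence of its midpoint in the hyperplane. Remove from $X$ a thin open regular neighbourhood of the union of the vertices and the special edges. What remains is a compact surface $Q$ with boundary, possibly empty or disconnected.

A tree with $l$ leaves is cut by its branch points into at most $2l$ arcs. The fixed paths make at most $2n$ further cuts. So $H \cap Q$ and $H' \cap Q$ each consist of at most $4n$ arcs. Apply Theorem~\ref{thm-untangle} in each component of $Q$ and extend by the identity. This gives a homeomorphism $h$ of $X$, which is the identity on the fixed paths, so that $h(H)$ and $H'$ meet in $O(n^4)$ points.

The space $X - h(H)$ is connected. In it, $H' - h(H)$ is two-sided and has $O(n^4)$ components. So any two points of $X - (h(H) \cup H')$ are joined by a path that avoids $h(H)$ and crosses each of these components at most once. Fix a base point. For each petal $e$ of $R$ we now find a based loop $\gamma_e$ with two properties: it crosses $h(H)$ exactly once, positively, in the component belonging to $e$; and it crosses $H'$ only $O(n^4)$ times.

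By the first property, $q h^{-1}(\gamma_e)$ represents $e$. By the second, $q'(\gamma_e)$ is represented by a word of length $O(n^4)$. So the isomorphism $q'_* h_* q_*^{-1}$ has cost $\poly(n)$. It takes the class of $w_i$ to that of $w'_i$, because $h$ does not move the fixed paths.
\end{proof}

\subsection{Zippings}

For the rest of this section $(R, w)$ is a marked graph of size at most $n$. A \emph{side} is an occurrence of an edge in a loop. Between cyclically consecutive sides $e$ and $e'$ there is a \emph{corner}, from which the edges $\bar{e}$ and $e'$ issue.

\begin{definition}
A \emph{zipping} $Z$ of $(R, w)$ consists of a subdivision of $R$ and an integer $j(\kappa) \geq 0$ for each corner $\kappa$. We call the new vertices \emph{points} and the edges of the subdivision \emph{letters}. If a side runs from $\kappa$ to $\kappa'$, then it must have more than $j(\kappa) + j(\kappa')$ letters. Removing the first $j(\kappa)$ and the last $j(\kappa')$ of these leaves the \emph{gap} of the side.

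At each corner $\kappa$ we \emph{match} the initial segments, of $j(\kappa)$ letters, of the two issuing edges. Let $M(Z)$ be the quotient by all of these matchings. We require that no letter is identified with its own reverse, and that each edge of $R$ maps to a path in $M(Z)$ without backtracking.
\end{definition}

The gaps of $w_i$ join up to form a closed path in $M(Z)$. We mark $M(Z)$ with these paths. Their total length is the \emph{defect}, denoted $\defect(Z)$. The quotient map is a composition of folds, so it is a morphism $(R, w) \to M(Z)$.

There are two basic operations on zippings. To \emph{unzip} is to decrease some of the numbers $j(\kappa)$. This gives a zipping $Z_1$ and a morphism $M(Z_1) \to M(Z)$.

For the second operation, the points fall into \emph{classes} according to their image in $M(Z)$. Call a class \emph{idle} if it contains no endpoint of a gap. Whenever a point of an idle class is matched, so are both of the adjacent letters. Thus an idle class is a vertex of valence two in $M(Z)$. We may \emph{delete} any union of idle classes from the subdivision, keeping the matched segments as they are. The result is a zipping. Its marked graph is $M(Z)$ with the corresponding vertices suppressed.

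We call $Z$ \emph{reduced} if it has no idle classes. In this case there is at most one class for each corner. So $M(Z)$ has at most $2n$ vertices. Its rank is at most $n$, so it has at most $3n$ edges.

\begin{theorem}
\label{thm-graphs}
If $Z$ is a reduced zipping of $(R, w)$, then there is a morphism $(R, w) \to M(Z)$ of cost $\poly(n, \log(\defect(Z) + 2))$.
\end{theorem}

The bound does not involve the number of letters of $Z$. The morphism will usually not be homotopic to the quotient map.

\subsection{Rounds}
\label{sec-rounds}

Suppose that $Z$ is reduced. The \emph{type} of a point is the path $ab$ in $M(Z)$ traced by the two adjacent letters, where we do not distinguish $ab$ from $\bar{b}\bar{a}$. There are at most $P = 36n^2$ types. Fix a type $ab$ that occurs, and let $Y$ be the set of points having this type. The \emph{round} for $ab$ has three stages.

We first unzip as follows, reading each matched segment away from its corner.
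\begin{itemize}
\item If $a \neq b$, we remove the last letter of each segment that ends in $a$ or $\bar{b}$.
\item If $a = b$, we remove from each segment its longest suffix which is a power of $a$ or of $\bar{a}$.
\end{itemize}
Call the result $Z_1$. No endpoint of a gap of $Z_1$ lies in $Y$. Indeed, a point of $Y$ is preceded by $a$ or $\bar{b}$ and is followed by $b$ or $\bar{a}$, and when $a \neq b$ the sets $\{a, \bar{b}\}$ and $\{b, \bar{a}\}$ are disjoint. Matched points in the interior of a segment have equal types. So $Y$ is a union of idle classes of $Z_1$.

Second, we delete $Y$ to obtain $Z_2$. Third, we delete all remaining idle classes to obtain a reduced zipping $Z_3$. There are natural morphisms
\[
M(Z_3) \longrightarrow M(Z_2) \stackrel{f}{\longrightarrow} M(Z).
\]
The first is a subdivision. The map $f$ sends each edge to a single edge, to the path $ab$ or its reverse, or to a power of $a$.

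We claim that $M(Z_2)$ has at most $8n$ edges; thus the subdivision has cost $O(n)$. If $a \neq b$ then unzipping adds at most $n$ edges, and the claim follows. If $a = b$ then the edges not mapping to powers of $a$ are unaffected by the first two stages, so there are at most $3n$ of them. Each vertex of $M(Z_2)$ is a vertex of $R$ or lies on one of these edges. So there are at most $7n$ vertices. The rank is at most $n$, and again the claim follows.

\begin{lemma}
\label{lem-literal}
If $Z$ is reduced and has $\ell$ letters, then the quotient map $R \to M(Z)$ has cost $\poly(n, \log(\ell + 2))$.
\end{lemma}

\begin{proof}
Repeatedly perform the round for the most frequent type. Each round removes a proportion at least $1/P$ of the points. After $O(P \log(\ell + 2))$ rounds no points remain, and the marked graph is $(R, w)$. The quotient map is, letter for letter, the composition of the natural morphisms. Each of these has cost $O(n \log(\ell + 2))$.
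\end{proof}

To remove the dependence on $\ell$ from a single round we need some arithmetic.

\begin{lemma}
\label{lem-gcd}
Suppose that $A$ and $L$ are integer matrices and $c$ is an integer vector, of total bit-length $s$. Suppose that $Ax = c$ has an integer solution for which the entries of $Lx$ have greatest common divisor one. Then it has such a solution of bit-length $\poly(s)$.
\end{lemma}

\begin{proof}
Smith normal forms, with their unimodular multipliers, can be computed in polynomial time~\cite{KB}. So we can parametrise the integer solutions by a vector $y$ and, after a unimodular change in the target, assume that $Lx$ has entries $b_i + d_i y_i$ with $d_1 \mid d_2 \mid \cdots$. Some of the $d_i$ may vanish. All of these data have polynomial bit-length. By hypothesis, no prime divides $d_1$ and all of the $b_i$.

If the entries after the first vanish identically, then $b_1 + d_1 y_1 = \pm 1$ has a solution, and hence a short one. Otherwise choose $y_i \in \{0, 1\}$, for $i \geq 2$, so that those entries have a non-zero greatest common divisor $g$. No prime divides all of $b_1$, $d_1$, and $g$. By the Chinese remainder theorem, some $y_1 \in [0, g)$ makes $b_1 + d_1 y_1$ coprime to $g$.
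\end{proof}

\begin{lemma}
\label{lem-round}
For every round there is a morphism $M(Z_3) \to M(Z)$ of cost $\poly(n, \log(\defect(Z) + 2))$.
\end{lemma}

\begin{proof}
If $a \neq b$ the natural morphism will do. Suppose that $a = b$. Then $a$ is a loop edge at a vertex $v$ of $M(Z)$. Let $\Lambda$ be the preimage of this circle in $M(Z_2)$. Write $f(e) = a^{m_e}$ for the edges $e$ of $\Lambda$.

We recover $M(Z)$ from a subdivision of $M(Z_2)$ by matching the removed suffixes again. Each such matching folds together two paths in $\Lambda$ with a common initial vertex. It follows that $\Lambda$ is connected, that $f$ is injective on the complement of $\Lambda$, and that $f$ maps $\pi_1(\Lambda)$ onto $\langle a \rangle$. The last condition says that the sums of the $m_e$ along a basis of cycles of $\Lambda$ have greatest common divisor one.

Let $a^{y_\kappa}$ be the suffix removed at the corner $\kappa$. Suppose that a side from $\kappa$ to $\kappa'$ has gap $u$ in $Z$ and gap $u_2$ in $Z_2$. Then
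\begin{equation}
\label{eq-gap}
f(u_2) = a^{y_\kappa} \cdot u \cdot a^{-y_{\kappa'}}.
\end{equation}
The path $u_2$ never has two consecutive edges in $\Lambda$, since the points of $Y$ were deleted. So comparing the exponents of $a$ in \eqref{eq-gap} gives linear equations in the $m_e$ and $y_\kappa$. Each involves at most three unknowns, with coefficients $\pm 1$, and has constant term at most $\defect(Z)$ in absolute value. As the system is consistent, it has only $\poly(n)$ distinct equations.

By Lemma~\ref{lem-gcd} there is an integer solution $(m', y')$, of bit-length $\poly(n, \log(\defect(Z) + 2))$, whose cycle sums still have greatest common divisor one. Define $f'(e) = a^{m'_e}$ on $\Lambda$, and $f' = f$ elsewhere. Then \eqref{eq-gap} holds up to homotopy for $f'$ and $y'$. The powers of $a$ cancel at the corners, so $f'$ respects the loops.

Finally, any two vertices of $\Lambda$ are joined by a path in $\Lambda$ whose image under $f'$ is homotopic to any prescribed power of $a$. So every closed path in $M(Z)$ lifts, up to homotopy. Thus $f'$ is surjective on fundamental groups. We precompose it with the subdivision.
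\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-graphs}]
Let $D$ be the number of interior points of gaps, counted once for each side. So $D \leq \defect(Z) \leq D + n$. Perform the round for the type that is most frequent among these points; if $D = 0$, use any type that occurs. Unzipping adds interior points to the gaps, but at most one at each end of a gap survives the deletion of $Y$. So the new value of $D$ is at most
\[
(1 - 1/P) D + 2n.
\]
Repeat until there are no points left. Every round deletes a point, so we obtain a finite sequence of morphisms
\[
(R, w) = M_k \to M_{k-1} \to \cdots \to M_0 = M(Z).
\]
By the displayed estimate, $D$ never exceeds the larger of $\defect(Z)$ and $4nP$. Also there is an index $k_0 = O(P \log(\defect(Z) + 2))$, with $k_0 \leq k$, from which onwards $D \leq 4nP$. Thus $M_i$ has size $\poly(n)$ for all $i \geq k_0$.

Call the morphism $M_i \to M_{i-1}$ \emph{exceptional} if $i \leq k_0$ or if it lowers the rank. At most $k_0 + n$ morphisms are exceptional. We replace each of them using Lemma~\ref{lem-round}. The others form at most $n + 1$ intervals. The two ends of such an interval have equal rank and polynomial size. So Proposition~\ref{prop-equivalence} replaces the entire interval by one morphism of cost $\poly(n)$. Composing the replacements proves the theorem.
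\end{proof}

\section{The isomorphism problem for hyperbolic groups}
\label{sec-iso}

\subsection{From homomorphisms to zippings}
\label{sec-lift}

Suppose that $A = \langle S \mid w \rangle$ is a triangular presentation. We regard it as a marked graph $(R, w)$, where $R$ is the rose with petals $S$. For a zipping $Z$, let $X(Z)$ be the complex obtained by attaching a disc to $M(Z)$ along each loop. Every morphism $(R, w) \to M(Z)$ induces an epimorphism $A \to \pi_1(X(Z))$.

We will use the following construction twice. Let $\phi \from A \to G$ be a homomorphism to a torsion-free group. Let $\Omega$ be a free $G$--set, regarded as disjoint from $G$. Suppose that for all $x, y \in G$ we have a sequence $\sigma(x, y)$ of distinct elements of $\Omega$. Suppose that $\sigma$ is equivariant, is reversed by swapping $x$ and $y$, and is empty when $x = y$.

Let $\widetilde{R}$ be the cover of $R$ with vertex set $G$ and with an edge from $x$ to $x\phi(s)$ for each $s \in S$. Subdivide each edge by points \emph{named} by the terms of its sequence. The original vertices are named by themselves. The relators lift to triangles. At each corner choose $j(\kappa)$ so that the two issuing sequences share their first $j(\kappa)$ terms, and so that the two chosen segments of any side have no term in common.

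These data define a zipping. For, the lifted matchings only identify vertices with equal names. If a letter were identified with its reverse, then an element of $G$ would swap two elements of $\Omega$, and so would have order two. If an edge backtracked at a point, then an element fixing the name of the point would take the name of one neighbour to that of the other. But these two names are distinct.

The group $G$ acts freely on the zipped cover, since it acts freely on names. The quotient is $M(Z)$. Fix an equivariant map $\Omega \to G$, so that each vertex of the zipped cover determines an element of $G$. Give an edge from $p$ to $q$ the \emph{label} $p^{-1} q$. This descends to a labelling $\lambda$ of $M(Z)$. We extend $\lambda$ multiplicatively to paths. Every loop has trivial label, and $\phi$ factors as
\begin{equation}
\label{eq-factor}
A \twoheadrightarrow \pi_1(X(Z)) \stackrel{\lambda}{\longrightarrow} G.
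\end{equation}
Finally we delete the idle classes, multiplying labels accordingly.

\begin{proposition}
\label{prop-lift}
Suppose that $G$ is torsion-free, with a hyperbolic presentation of size at most $N$. Suppose that $A$ has a triangular presentation of length at most $n$, and that $\phi \from A \to G$ is a homomorphism. Then there is a reduced zipping $Z$, a labelling $\lambda$ satisfying \eqref{eq-factor}, and a number $t = \poly(N, n)$ so that the following hold.
\begin{enumerate}
\item The label of any subpath of a gap has length at most $t$ in $G$. The same holds for any subpath of a petal $s$ with $|\phi(s)| \leq 1$.
\item We have $\defect(Z) \leq 2^{\poly(N, n)}$.
\item Each petal $s$ has at most $2^{\poly(N)} (|\phi(s)| + 1)$ letters.
\end{enumerate}
\end{proposition}

\begin{proof}
List one triangle for each relator. Take $\Omega$ to be a copy of $G$, and use the sequences and integers of Lemma~\ref{lem-sequences}. The points of a gap have distinct names, lying in a set of diameter at most $t$ that also contains the names of its ends. This gives (2) and the first part of (1). The rest follows from Lemma~\ref{lem-cylinders}(2). Deleting idle classes preserves all three properties.
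\end{proof}

\subsection{Certificates for compressed words}

\begin{theorem}
\label{thm-cwp}
There is a polynomial-time verifier that takes a finite presentation of a group $G$, a straight-line program of size $n$ for a word $u$, and a certificate. If it accepts, then $u =_G 1$. Conversely, suppose that $u =_G 1$, that $G$ is torsion-free, and that the presentation is hyperbolic of size at most $N$. Then some certificate of size $\poly(N, n)$ is accepted.
\end{theorem}

\begin{proof}
We may assume that the program is in normal form. Call a variable \emph{terminal} if its right-hand side is a letter. The other productions $V = UW$ give relators $UWV^{-1}$, and so a triangular presentation on the variables. The first part of the certificate consists of
\begin{itemize}
\item an alphabet $E$ and, for each $e \in E$, a word $\lambda(e)$ in the generators of $G$,
\item a program producing a word $\theta_V$ over $E^{\pm 1}$ for each variable $V$, and
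\item an integer $j(\kappa)$, in binary, for each corner.
\end{itemize}
For each relator, the verifier checks that the cyclic word $\theta_U \theta_W \theta_V^{-1}$ cancels by the stated amounts at its three corners, without overlap. This needs only extraction of factors and tests of equality. It then builds a program for the uncancelled word $\gamma$. There remain the following claims, in $G$:
\begin{itemize}
\item $\lambda(\gamma) = 1$ for each relator,
\item $\lambda(\theta_V)$ equals the letter of $V$, for each terminal $V$, and
\item $\lambda(\theta_V) = 1$ for the variable $V$ producing $u$.
\end{itemize}
The first two imply, by induction, that $\lambda(\theta_V)$ equals the evaluation of $V$ in $G$. The third then gives $u =_G 1$.

Each claim gives the value of $\lambda$ on a compressed word. The verifier puts the program for this word in normal form. For each of its variables the second part of the certificate supplies an explicit word in the generators of $G$. It also supplies van Kampen diagrams which show that these words respect the productions and that the last one has the claimed value. This proves soundness.

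Now suppose that the hypotheses of the converse hold. Apply Proposition~\ref{prop-lift} to the evaluation homomorphism. Let $E$ be the set of edges of $M(Z)$, and let $\theta_V$ be the path traced by the petal $V$. Evaluations have length at most $2^{\poly(n)}$. So, by property (3) and Lemma~\ref{lem-literal}, the words $\theta_V$ have a program of polynomial size. By property (1), every factor of a word appearing in a claim has label of length at most $3t$. Edges that appear in no claim can be relabelled by the identity. So all of the explicit words can be chosen of polynomial length. The isoperimetric inequality then provides diagrams of polynomial size.
\end{proof}

\subsection{Inverting an isomorphism}

\begin{proposition}
\label{prop-equations}
Suppose that $G$ is torsion-free, with a hyperbolic presentation of size at most $N$. If a system of equations over $G$, of total length $n$, has a solution, then it has one given by a program of size $\poly(N, n)$.
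\end{proposition}

\begin{proof}
Let $\Sigma$ be the generating set of $G$. Adding trivial generators, we may assume that $|\Sigma| \geq 2$. Let $A$ be the group generated by $\Sigma$ and the unknowns, with the equations as relators. Make this presentation triangular. A solution is a homomorphism $\phi \from A \to G$ that is the identity on $\Sigma$. Apply Proposition~\ref{prop-lift} to one such.

For each $s \in \Sigma$ add to $R$ a new petal $c_s$, consisting of one letter, with label $s$. Add the loops $s \bar{c}_s$ and $c_s$, and also the loops $c_s c_{s'}$ for $s \neq s'$. Take $j = 0$ at all of the new corners. The enlarged zipping is reduced and still has defect at most $2^{\poly(N, n)}$. Let $M$ be its marked graph. Relabel by the identity every edge of $M$ that lies in no gap. All labels now have length at most $t$. The old loops and the loops $s \bar{c}_s$ still have trivial label.

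Theorem~\ref{thm-graphs} gives a morphism $f$ from the enlarged rose to $M$ of cost $\poly(N, n)$. Let $b$ be a lift of the image of the vertex to the universal cover of $M$. Each $f(c_s)$ acts on this tree with translation length one, along an axis all of whose edges cover $c_s$. The product $f(c_s) f(c_{s'})$ has translation length two, so the two axes meet. By the Helly property all of the axes share a vertex $o$.

Two of these axes have no edge in common. So, for some $s$, the vertex $o$ is the nearest point to $b$ on the axis of $f(c_s)$. The lift of the path $f(c_s)$ starting at $b$ therefore passes through $o$. Let $g$ be a prefix of $f(c_s)$ whose lift ends there. Then $g$ has a program of polynomial size, and $\bar{g} f(c_{s'}) g$ is homotopic to $c_{s'}$, relative to its endpoints, for every $s' \in \Sigma$.

Define $\psi(x) = \lambda(\bar{g} f(x) g)$ for each petal $x$. This kills the relators of $A$, and $\psi(s) = \psi(c_s) = s$ for $s \in \Sigma$. So $\psi$ is a solution of polynomial cost.
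\end{proof}

\begin{corollary}
\label{cor-inverse}
Let $G$ be as above, and let $B$ be a group with a presentation of length $n$. If an isomorphism $\iota \from G \to B$ has cost $c$, then $\iota^{-1}$ has cost $\poly(N, n, c)$.
\end{corollary}

\begin{proof}
Take as unknowns the generators of $B$ and the variables of a program for $\iota$. Take as equations the relators of $B$, the productions, and, for each generator $s$ of $G$, the equation saying that the variable producing $\iota(s)$ equals $s$. A solution in $G$ is a homomorphism $\psi \from B \to G$ with $\psi \iota = \mathrm{id}$. The only one is $\iota^{-1}$. Now apply Proposition~\ref{prop-equations}.
\end{proof}

\subsection{Free factors}

We call a group \emph{indecomposable} if it is not cyclic and is not a non-trivial free product. Recall that a finitely generated torsion-free group has a \emph{Grushko decomposition} $A_1 * \cdots * A_k * F$, with each $A_i$ indecomposable and $F$ free. The conjugacy classes of the $A_i$ and the rank of $F$ are unique; see~\cite{LS}.

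\begin{lemma}
\label{lem-one-ended}
Suppose that $G$ is torsion-free, with a hyperbolic presentation of size at most $N$. Suppose that $A$ is indecomposable, has a presentation of length $n$, and admits an injection $\phi \from A \to G$. Then there is a homomorphism $A \to G$, of cost $\poly(N, n)$, whose image is conjugate to $\phi(A)$.
\end{lemma}

\begin{proof}
Make the presentation triangular and apply Proposition~\ref{prop-lift}. As $\phi$ is injective, the first map in \eqref{eq-factor} is an isomorphism. Remove from $X(Z)$ the open edges that lie in no gap. No disc is attached along these. So $\pi_1(X(Z))$ is the free product of a free group and the fundamental groups of the remaining components. Since $A$ is indecomposable, the inclusion of one component $X_0$ induces an isomorphism of fundamental groups.

Let $\lambda_0$ agree with $\lambda$ on $X_0$ and be trivial on all other edges. Every loop has trivial $\lambda_0$--label. The resulting homomorphism from $\pi_1(X(Z))$ agrees with $\lambda$ on $\pi_1(X_0)$, so its image is conjugate to $\phi(A)$. The $\lambda_0$--label of each edge has length at most $t$. We compose $\lambda_0$ with the morphism given by Theorem~\ref{thm-graphs}.
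\end{proof}

The next proof uses Dunwoody's tracks~\cite{Dunwoody}, which appear as the classes of a zipping.

\begin{lemma}
\label{lem-grushko}
Suppose that $G$ is torsion-free, with a hyperbolic presentation of size at most $N$. Then there are presentations of indecomposable groups $A_i$ and a basis of a free group $F$, of total length $\poly(N)$, and there is an isomorphism
\[
\iota \from G \to A_1 * \cdots * A_k * F
\]
so that $\iota$ and $\iota^{-1}$ have cost $\poly(N)$.
\end{lemma}

\begin{proof}
A Grushko decomposition gives an action of $G$ on a tree $T$, without inversions. Its edge stabilisers are trivial and its vertex stabilisers are trivial or indecomposable. Fix a vertex $o$ of $T$. We apply the construction of Section~\ref{sec-lift} to a triangular presentation of $G$, with $\phi$ the identity. Take $\Omega$ to be the set of edges of $T$, and let $\sigma(x, y)$ list the edges of $[xo, yo]$. At every corner, match the entire common initial segment.

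Each gap is now a single letter. So the discs of $X(Z)$ are triangles, and $\defect(Z) = O(N)$. By \eqref{eq-factor} the map $G \to \pi_1(X(Z))$ is an isomorphism. Thus the zipped cover is the one-skeleton of the universal cover of $X(Z)$. In this cover, the names of the ends of a gap determine a vertex of $T$. It is the common vertex of two edges of $T$, or it is $xo$ if one end is named $x \in G$. The three gaps of a triangle determine the same vertex, namely the centre of the corresponding tripod in $T$.

Take disjoint copies of the triangles of $X(Z)$. Glue two sides whenever they are the same edge of $X(Z)$, and make no other identifications. Let $X_1, \ldots, X_m$ be the resulting components. We recover $X(Z)$ from these, and the remaining edges, by identifying vertices. Therefore
\[
\pi_1(X(Z)) \cong \pi_1(X_1) * \cdots * \pi_1(X_m) * F
\]
with $F$ free. Since $Z$ is reduced, choosing maximal trees gives presentations of total length $O(N)$, and the displayed isomorphism has cost $O(N)$.

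Vertex links in $X_i$ are connected. So any two triangles in the universal cover of $X_i$ are joined by a chain of triangles that meet along edges. Thus they all determine the same vertex of $T$, and $\pi_1(X_i)$ fixes it. By Kurosh's theorem, a free factor of $G$ that lies in a vertex stabiliser is a free factor of that stabiliser. So $\pi_1(X_i)$ is trivial or indecomposable. We discard the trivial factors, sending their generators to the identity, and call the others $A_i$.

Theorem~\ref{thm-graphs} now gives an epimorphism $\iota$ of cost $\poly(N)$. Its target is isomorphic to $G$, so it is an isomorphism by Theorem~\ref{thm-hopf}. Corollary~\ref{cor-inverse} bounds the cost of its inverse.
\end{proof}

\subsection{Solving the isomorphism problem}

\begin{theorem}
\label{thm-main}
There is a polynomial $p$ with the following property. Suppose that $G$ and $G'$ are isomorphic torsion-free groups, given by hyperbolic presentations of size at most $N$. Then there is an isomorphism $\phi \from G \to G'$ so that both $\phi$ and $\phi^{-1}$ have cost at most $p(N)$.
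\end{theorem}

\begin{proof}
Lemma~\ref{lem-grushko} gives isomorphisms
\[
\iota \from G \to A_1 * \cdots * A_k * F
\quad \mbox{and} \quad
\iota' \from G' \to A'_1 * \cdots * A'_{k'} * F'.
\]
By uniqueness of the Grushko decomposition, $k = k'$ and the groups $F$ and $F'$ have the same rank. After reordering, $A_i$ is isomorphic to $A'_i$.

So $A_i$ embeds in $G'$ with image $(\iota')^{-1}(A'_i)$. Lemma~\ref{lem-one-ended} gives a homomorphism $A_i \to G'$, of polynomial cost, onto a conjugate of this subgroup. Compose it with $\iota'$ and then with the retraction onto $A'_i$ that kills the other factors. The retraction maps every conjugate of $A'_i$ onto $A'_i$. So we obtain an epimorphism $\alpha_i \from A_i \to A'_i$ of polynomial cost.

Let $\alpha$ be the free product of the $\alpha_i$ and a bijection between the bases of $F$ and $F'$. Then $\phi = (\iota')^{-1} \alpha \iota$ is an epimorphism of polynomial cost. By Theorem~\ref{thm-hopf} it is an isomorphism. By Corollary~\ref{cor-inverse} its inverse has polynomial cost.
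\end{proof}

\begin{theorem}
\label{thm-NP}
The isomorphism problem for hyperbolic presentations of torsion-free groups lies in $\NP$.
\end{theorem}

\begin{proof}
The certificate contains programs for a map $\phi$ from the generators of $G$ to words in those of $G'$, and for a map $\psi$ in the other direction. From these the verifier builds programs for the words
\[
\phi(r), \qquad \psi(r'), \qquad \psi(\phi(s)) s^{-1}, \qquad \phi(\psi(s')) (s')^{-1}.
\]
Here $r$ and $s$ range over the relators and generators of $G$, and $r'$ and $s'$ over those of $G'$. The rest of the certificate shows, as in Theorem~\ref{thm-cwp}, that all of these words are trivial. If the verifier accepts, then $\phi$ and $\psi$ are mutually inverse isomorphisms. Conversely, if the groups are isomorphic, then Theorems~\ref{thm-main} and~\ref{thm-cwp} provide a certificate of polynomial size.
\end{proof}

\begin{remark}
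The verifier is sound for all finite presentations. Hence the isoperimetric constants cannot be dropped from the bound on the certificate. Otherwise, comparing a presentation with the empty one would decide whether it presents the trivial group.
\end{remark}

\section{Further decision problems}

\subsection{Small cancellation groups}

\begin{corollary}
\label{cor-sc}
The isomorphism problem for finite $C'(1/6)$ presentations in which no relator is a proper power lies in $\NP$. Graph isomorphism reduces to it in polynomial time.
\end{corollary}

\begin{proof}
Such presentations satisfy Dehn's algorithm and define torsion-free groups~\cite[Chapter~V]{LS}. So Theorem~\ref{thm-NP} applies with $K = 1$.

For the reduction, we may assume that the two simple graphs have the same number $m$ of vertices, are connected, and have minimal valence at least three. (Join each to a complete graph on four vertices.) Given such a graph $\Delta$, take a generator $c_v$ for each vertex. For each edge $e = uv$ take generators $a_e, b_e, t_e$ and the relator
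\[
c_u \, t_e \, c_v \, t_e^{-1} \, a_e \, b_e \, a_e^{-1} \, b_e^{-1}.
\]
The relators have length eight and the pieces have length one. So the presentation is of the required kind. It defines the free product of $\pi_1(Y_\Delta)$ with a free group of rank $m - 1$. Here $Y_\Delta$ has an oriented circle for each vertex and an oriented torus with two holes for each edge. The boundary components of the torus are glued, preserving orientation, to the two corresponding circles.

Isomorphic graphs give homeomorphic spaces, and so isomorphic groups. Conversely, suppose that the groups are isomorphic. By uniqueness of the Grushko decomposition, $\pi_1(Y_\Delta) \cong \pi_1(Y_{\Delta'})$. The two spaces consist of hyperbolic surfaces glued along their boundaries, with at least three surfaces at each circle. Lafont~\cite{Lafont} proves that such spaces are homeomorphic whenever their fundamental groups are isomorphic. A homeomorphism preserves the branching circles and the complementary surfaces. So it induces an isomorphism $\Delta \cong \Delta'$.
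\end{proof}

\subsection{Compressed homomorphisms and equations}

\begin{corollary}
\label{cor-further}
The following problems lie in $\NP$, where the groups are torsion-free and are given in the input by hyperbolic presentations.
\begin{enumerate}
\item Decide if a given straight-line program defines an isomorphism from $G$ to $G'$.
\item Decide if a given finite system of equations has a solution in $G$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1) we guess a program for the inverse, using Corollary~\ref{cor-inverse}, and continue as in the proof of Theorem~\ref{thm-NP}. For (2) we guess a program for a solution, using Proposition~\ref{prop-equations}, and certify each equation by Theorem~\ref{thm-cwp}.
\end{proof}

\end{document}
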